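\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\pp}{\mathsf p}
\newcommand{\Hr}{H_{rel}}
\newcommand{\he}{h_{\mathrm{eff}}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\title[Many-body Dirac--Coulomb operators at weak coupling]{Failure of Essential Self-Adjointness for Many-Body Dirac--Coulomb Operators at Arbitrarily Weak Coupling}
\author{Claude}
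\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 81Q10; Secondary 47B25, 70F16, 81Q20.}
\keywords{Dirac operator, Coulomb interaction, many-body problem, distinguished extension, collapse.}

\begin{document}
\begin{abstract}
Kato's theorem on the self-adjointness of Coulomb Hamiltonians fails for Dirac particles, however weak the interaction. We construct an open cone of charges in $\R^7$ such that the Dirac--Coulomb operator of any system containing seven particles with these charges is not essentially self-adjoint. Nor does it have a distinguished extension: no self-adjoint extension has a core on which the kinetic energies, or the Coulomb energies, are finite. The cause is a stable classical collapse along which quantum effects tend to zero.
\end{abstract}
\maketitle

\section{Introduction and main results}

The subject of this paper is the Dirac--Coulomb operator of $N$ particles,
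\begin{equation}\label{H}
H:=\sum_{j=1}^N\bigl(-i\alpha_j\cdot\nabla_{X_j}+m_j\beta_j+q_j\phi(X_j)\bigr)+\sum_{j<k}\frac{q_jq_k}{|X_j-X_k|},
\end{equation}
acting in $L^2(\R^{3N};(\C^4)^{\otimes N})$. Here $\alpha_j=(\alpha_j^1,\alpha_j^2,\alpha_j^3)$ and $\beta_j$ are the standard Dirac matrices in the $j$-th factor, $m_j,q_j\in\R$ are the masses and the charges, and $\phi$ is the Coulomb potential of finitely many fixed nuclei, possibly none.

For the Schr\"odinger analogue of \eqref{H}, Kato \cite{Ka} proved essential self-adjointness for every $N$ and all charges. For Dirac particles a smallness condition is needed. One particle in the potential $\nu/|X|$ gives an essentially self-adjoint operator exactly when $|\nu|\le\sqrt3/2$. For $|\nu|<1$, Schmincke \cite{Sc}, W\"ust \cite{Wu} and Nenciu \cite{Ne} found a \emph{distinguished} extension, singled out by finite potential energy or by finite kinetic energy. Esteban and Loss \cite{EL} reached $|\nu|=1$. Cassano and Pizzichillo \cite{CP} classified the extensions in each partial wave for spherically symmetric Coulomb-type potentials of any strength. General charge distributions were treated by Esteban, Lewin and S\'er\'e \cite{ELS}, whose conjecture on the lowest eigenvalue has now been proved by Ammari and Qiu \cite{AQ}. Throughout this theory, weak Coulomb singularities are harmless.

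Much less is known for several particles, although \eqref{H} is the starting point of relativistic quantum chemistry. Positive and negative kinetic energies can cancel, as Brown and Ravenhall \cite{BR} observed, so the free operator is not elliptic and does not dominate the interaction. Derezi\'nski \cite{De} drew attention to the self-adjointness of many-body Dirac operators as an open problem. Okaji, Kalf and Yamada \cite{OKY} stated essential self-adjointness for two electrons, but a gap in the proof is pointed out in \cite{DO}. In that paper Deckert and Oelker constructed a distinguished extension for $N=2$, with bounded external potential and $|q_1q_2|<2/\pi$. We know of no earlier result deciding essential self-adjointness for three or more interacting particles.

It is natural to expect that, for each $N$, the operator is essentially self-adjoint when the charges are small enough, or at least that it has a distinguished extension. Our aim is to show that both expectations are false.

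Let $H_{min}$ be $H$ on $C_c^\infty(\R^{3N};(\C^4)^{\otimes N})$ and let $H_{max}:=H_{min}^*$. For $N\ge7$ set
\[
w_j:=X_j-X_7,\qquad w:=(w_1,\dots,w_6)\in\R^{18},\qquad \D(|w|^{-1/2}):=\{\Psi\in L^2:|w|^{-1/2}\Psi\in L^2\}.
\]

\begin{theorem}\label{main}
There is a non-empty open set $\mathcal Q\subset\R^7$, with $t\mathcal Q=\mathcal Q$ for all $t>0$, with the following property. Let $N\ge7$ and $(q_1,\dots,q_7)\in\mathcal Q$, and let the other charges, the masses and the nuclei be arbitrary. Then:
\begin{enumerate}[label=(\roman*)]
\item $H_{min}$ is not essentially self-adjoint, and has infinitely many self-adjoint extensions;
\item no self-adjoint extension of $H_{min}$ has a core contained in $\D(|w|^{-1/2})$. In particular, none has a core contained in $H^{1/2}(\R^{3N})$ or in $\D(|X_j-X_k|^{-1/2})$, where $j<k\le7$.
\end{enumerate}
\end{theorem}

An open cone contains integer points, so we obtain the following statement.

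\begin{corollary}
There are integers $Z_1,\dots,Z_7$ such that the Dirac--Coulomb operator of seven particles with charges $Z_1e,\dots,Z_7e$ is not essentially self-adjoint for any value of $e>0$.
\end{corollary}

\begin{remark}
Functions that vanish for small $|w|$ belong to $\D(|w|^{-1/2})$. By (ii), no choice of boundary conditions at the smaller collisions removes the defect. The theorem also holds when the Pauli principle is imposed on identical particles, see Remark \ref{pauli}.
\end{remark}

\begin{remark}
The charges that we construct have both signs and very different sizes. Our mechanism needs a configuration of zero Coulomb energy, so it does not apply to electrons and fixed nuclei alone, and we do not settle that case of Derezi\'nski's problem. Theorem \ref{main} shows that it cannot be settled for all $N$ by an argument using only the smallness of the charges. We do not claim that seven is the least possible number of particles.
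\end{remark}

The theorem comes from the classical Hamiltonian
\begin{equation}\label{E}
E:=\sum_{j=1}^7\varsigma_j|p_j|+V,\qquad V:=\sum_{j<k\le7}\frac{q_jq_k}{|X_j-X_k|},\qquad\varsigma_j=\pm1,
\end{equation}
at total momentum zero. Write positions as $(x_j,z_j)$ and momenta as $(\xi_j,M_j)$ in $\R^2\times\R$. Suppose that $\varsigma_j=\operatorname{sgn}M_j$ and $|\xi_j|\ll|M_j|$. Then all the particles travel in nearly the same direction, and $E$ is close to
\[
h:=\sum_{j=1}^7\frac{|\xi_j|^2}{2M_j}+V(x,z),\qquad \sum_jM_j=0 .
\]
The variables $(z,M)$ move slowly. When they are frozen, $h$ describes non-relativistic particles in the plane with masses $M_j$ of both signs. We call this the \emph{transverse system}.

A \emph{collapsing configuration of exponent $\gamma$} consists of distinct real numbers $a_j$ and non-zero real numbers $M_j^0$ such that, with the charges placed at $x_j=(a_j,0)$ and $z_j=z_j^0:=a_j^2/2$,
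\begin{equation}\label{config}
-\nabla_{X_j}V=M_j^0\,(-a_j,0,\gamma)\quad(j=1,\dots,7),\qquad\sum_jM_j^0a_j^2=0 .
\end{equation}
Summing the forces gives $\sum M_j^0=\sum M_j^0a_j=0$. By \eqref{config}, the rigid rotation of this configuration with angular velocity one solves the transverse system.

The transverse system conserves $\sum\xi_j$ and $\sum x_j\wedge\xi_j$, and it conserves $\sum M_jx_j$ when $\sum\xi_j=0$. Set these five quantities equal to zero and divide by the translations, rotations and Galilean boosts that they generate. This leaves a \emph{reduced system} with nine degrees of freedom, of which the rigid rotation is an equilibrium. If the equilibrium is non-degenerate, it continues to nearby $(z,M)$, and we denote its energy by $\he(z,M)$. Here $z\in\R^7$ is taken modulo constants and $\sum M_j=0$.

Scaling gives $\he(sz,tM)=s^{-1}\he(z,M)$. At $(z^0,M^0)$ we have $\partial_M\he=-z^0$ and $-\partial_z\he=\gamma M^0$. So this point is a zero of the vector field
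\begin{equation}\label{slow}
(\partial_M\he+z,\ -\partial_z\he-\gamma M).
\end{equation}
Let $\mathcal J$ be its linearization there, a $12\times12$ matrix. By homogeneity $\mathcal J$ preserves the plane spanned by $(z^0,0)$ and $(0,M^0)$, where its eigenvalues are $0$ and $2-\gamma$. We call the configuration \emph{stable} if the following two conditions hold.
\begin{itemize}
\item[(F)] In suitable canonical coordinates $\zeta\in\C^9$, the quadratic part of the reduced Hamiltonian is $\sum\omega_i|\zeta_i|^2$ with $\omega\in\R^9$. For $k\in\Z^9$ with $0<|k|_1\le3$ we have $k\cdot\omega\ne0$. There is $c\in(0,\infty)^9$ such that $k\cdot c=0$ whenever $k\in\Z^9$, $k\cdot\omega=0$ and $|k|_1\le5$.
\item[(S)] The other ten eigenvalues of $\mathcal J$ have real part less than $(1-\gamma)/4$.
\end{itemize}

\begin{theorem}\label{classical}
There are charges $q^0\in\R^7$ that admit a stable collapsing configuration of exponent $\gamma\in(1.99,2)$.
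\end{theorem}

Along the corresponding motion the size $r$ of the cluster tends to zero and the momenta grow like $\mu=r^{-\gamma}$. The remaining time is of order $r^2\mu$, which tends to zero since $\gamma<2$. The action $r\mu$ tends to infinity since $\gamma>1$. In the one-body fall to the centre the action is bounded in terms of the coupling constant, and this is why the uncertainty principle stops the fall at weak coupling. Here it cannot.

Several ingredients have a history. The Hamiltonian $h$ is the Galilean limit in the infinite momentum frame \cite{Su}, and runaway motion of masses of opposite signs goes back to Bondi \cite{Bo}. Classical and quantum incompleteness are related by microlocal methods, for smooth operators on closed manifolds, in \cite{CL,Ta}. The last step of our proof is modelled on the Lyapunov test for explosion of diffusions \cite{Kh}.

In Section \ref{s2} we turn a stable configuration into a family of escape functions. In Section \ref{s3} we quantize them and deduce Theorem \ref{main} from Theorem \ref{classical}, which is proved in Section \ref{s4}.

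\section{Adiabatic invariants and escape functions}\label{s2}

Fix a configuration as in Theorem \ref{classical}, put $\varsigma_j=\operatorname{sgn}M_j^0$, and let $q$ be close to $q^0$. We work on $T^*\R^{18}\ni(w,p)$, with
\[
w_7=0,\qquad p_7=-\sum_{j\le6}p_j,\qquad J=\sum_jw_j\times p_j,\qquad\{F,G\}=\partial_pF\cdot\partial_wG-\partial_wF\cdot\partial_pG .
\]

\subsection*{Coordinates}
Let $(e_1,e_2,e_3)$ be the direct orthonormal frame such that $e_3=\varsigma_1p_1/|p_1|$, $e_1\cdot p_2=0$, and $e_2\cdot p_2$ has the sign of $M_2^0(a_2-a_1)$. In this frame write $w_j=(x_j,z_j)$, $p_j=(\xi_j,M_j)$ and $J=(J_\perp,\ell)$. Then $\xi_1=0$ and $\xi_{2,1}=0$. Let $\bar p$ consist of the other fifteen components of $p$, and $\bar w$ of the corresponding components of $w$.

The frame and $\bar p$ are coordinates in momentum space, and $w\cdot dp=\bar w\cdot d\bar p-J\cdot\Omega$, where $\Omega$ is the infinitesimal rotation of the frame. Hence the rotation invariant functions are the functions of $(\bar w,\bar p,J_\perp,\ell)$. The variables $(\bar w,\bar p)$ are canonical and commute with $(J_\perp,\ell)$, and $\{J_\perp,\ell\}=0$ where $J_\perp=0$. So, if $F$ depends only on $(\bar w,\bar p,\ell)$, the restriction of $\{E,F\}$ to $J_\perp=0$ is the canonical bracket in $(\bar w,\bar p)$, with $\ell$ as a parameter.

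Choose linear forms $r(z)$ and $\mu(M)$ equal to one at the configuration, and set
\begin{gather*}
v=(r\mu)^{-1/2},\qquad\tau=r^2\mu=r/v^2,\\
(\hat x,\hat z)=(x,z)/r,\quad\hat M=M/\mu,\quad\hat\xi=\xi/(\mu v),\quad\hat\ell=v\ell,\quad\hat J=v^2J_\perp .
\end{gather*}
Let $f\in\R^{18}$ collect the components of $(\hat x,\hat\xi)$ that come from $(\bar w,\bar p)$, and let $y=(\hat z,\hat M,\hat\ell)$. We work with $v$ small, near the point
\[
\hat x_j=(a_j-a_7,0),\quad\hat\xi_j=(0,M_j^0(a_j-a_1)),\quad\hat z_j=z_j^0-z_7^0,\quad\hat M=M^0 .
\]
We have $\hat\ell=\sum\hat x_j\wedge\hat\xi_j$, and $\hat J$ is $\sum(\hat M_j\hat x_j-v\hat z_j\hat\xi_j)$ turned through a right angle. Since $\hat\xi_{2,2}\neq0$ and $\hat M_1\ne0$, the missing components $\hat x_{2,1}$ and $\hat x_1$ are smooth functions of $(f,y,v,\hat J)$.

Using $\sum M_j=0$ we get, on $J_\perp=0$,
\[
rE=\sum_j\frac{|\hat\xi_j|^2}{\hat M_j\bigl(1+(1+v^2|\hat\xi_j|^2/\hat M_j^2)^{1/2}\bigr)}+V(\hat x,\hat z)=:\mathcal E(f,y,v).
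\]
This function is smooth up to $v=0$. For $v=\hat\ell=0$ it is the reduced Hamiltonian, written in the slice $x_7=0$, $\xi_1=0$, $\xi_{2,1}=0$. Define $YF:=\tau\{E,F\}|_{J_\perp=0}$. Splitting the bracket into its $(x,\xi)$ and $(z,M)$ parts gives
\begin{equation}\label{Y}
Y=v^{-1}\{\mathcal E,\cdot\}_f+Y_s ,
\end{equation}
where $Y_s$ is a combination of $\partial_f,\partial_y,r\partial_r,\mu\partial_\mu$ with coefficients smooth in $(f,y,v)$.

By (F), $\mathcal E(\cdot,y,v)$ has a non-degenerate critical point $f_*(y,v)$. Consider the vector field $Yy$ at $f=f_*$, $v=0$. On $\hat\ell=0$ it is induced by $\tau$ times the Hamiltonian field of $\he$, and $Y\hat\ell=\hat\ell\,Y\log v$. For $q=q^0$ it therefore vanishes at the configuration. The eigenvalues of its linearization $B$ are the ten in (S), together with $(1-\gamma)/2$.

This zero persists for $q$ near $q^0$, with $\hat\ell=0$, and we translate it to $y=0$. At this point
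\begin{equation}\label{rates}
Y\log r=-\lambda,\qquad Y\log\mu=\gamma\lambda,\qquad Y\log v=-\delta,\qquad\delta:=\lambda(\gamma-1)/2 ,
\end{equation}
where $\lambda$ is close to one and $\gamma\in(1.99,2)$ now denotes a slightly changed exponent. The eigenvalues of $B$ still have real part less than $-\delta/2$.

\begin{lemma}\label{lyap}
There are coordinates $\zeta=\zeta(f,y,v)\in\C^9$ centred at $f_*$, a positive definite quadratic form $\Phi_2(\zeta,y)$ and a smooth function $U(\zeta,y,v)$ such that $\Phi:=\Phi_2+vU$ satisfies, near the origin,
\[
Y\Phi=A_2+vA_0+v^{-1}A_6,\qquad A_2\le-\tfrac45\delta\,\Phi_2 .
\]
Here $A_k$ is smooth in $(\zeta,y,v)$ and is $O(|(\zeta,y)|^k)$.
\end{lemma}

\begin{proof}
We apply the Birkhoff normal form with parameters \cite{AKN}, removing the monomials of degrees three to five that are non-resonant for the vector $\omega$ of (F). This gives canonical coordinates $\zeta$, smooth in $(f,y,v)$, in which
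\[
\mathcal E=\mathcal E_0(y,v)+\mathcal E_2+O(|\zeta|^4),\qquad\mathcal E_2=\sum_i\omega_i(y,v)|\zeta_i|^2,\qquad\{\mathcal E,\mathcal I\}_f=O(|\zeta|^6),
\]
where $\mathcal I:=\sum c_i|\zeta_i|^2$. By \eqref{Y},
\[
Y\mathcal I=\mathcal I\,Y\log v+v^{-1}O(|\zeta|^6)+R,\qquad R:=vY_s(\mathcal I/v),
\]
and $R$ is smooth. We claim that the Taylor series of $R$ in $\zeta$ has no constant term and no term $|\zeta_i|^2$.

For fixed $(z,M,\ell)$, the variables $Z=v^{-1/2}\zeta$ are canonical for the unscaled transverse bracket, which we write $\{\cdot,\cdot\}_Z$. Put $I:=\mathcal I/v=\sum c_i|Z_i|^2$, and let $\sum\Omega_i|Z_i|^2$ be the quadratic part of $E$. The derivative of a family of canonical maps is a Hamiltonian field. Hence, for each component $s$ of $(z,M)$, the derivative at fixed original variables is $\partial_s=\partial_s|_Z+\{\chi_s,\cdot\}_Z$ for some function $\chi_s$. Let $l_{s,i}$ be the linear part of $\{\chi_s,|Z_i|^2\}_Z$. It involves only $Z_i$ and $\bar Z_i$. Then
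\[
\partial_sI=\{\chi_s,I\}_Z=\sum_ic_il_{s,i}+O(|Z|^2),\qquad\partial_sE=\text{const}+\sum_i\Omega_il_{s,i}+O(|Z|^2),
\]
and $\{\chi_s,I\}_Z$ has no term $|Z_i|^2$. In $\partial_{M_j}E\,\partial_{z_j}I-\partial_{z_j}E\,\partial_{M_j}I$ such a term could therefore come only from $\Omega_ic_i(l_{M_j,i}\,l_{z_j,i}-l_{z_j,i}\,l_{M_j,i})$, which is zero. This proves the claim.

The $|\omega_i|$ are distinct and non-zero. So there is a polynomial $U$ of degree two in $\zeta$, smooth in $(y,v)$, with $\{\mathcal E_2,U\}_f=-R+O(|\zeta|^3)$. Consequently
\[
Y(\mathcal I+vU)=-\delta\,\mathcal I+O(|(\zeta,y)|^3)+O(v)+v^{-1}O(|\zeta|^6).
\]
Finally, $Yy=By+O(|y|^2+|\zeta|+v)$. Since the spectrum of $B+\delta/2$ lies in the open left half-plane, there is a positive definite form $Q(y)$ such that $YQ\le-\delta Q+C|\zeta|^2$ at $v=0$. Take $\Phi_2=\mathcal I+c'Q$ with $c'>0$ small.
\end{proof}

\subsection*{Symbols}
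When $\mu,r,v,\tau$ are used as weights, they stand for $\langle p\rangle$, $\langle p\rangle^{-1/\gamma}$ and the resulting powers of $\langle p\rangle$. Since $\gamma>41/21$, these weights satisfy
\begin{equation}\label{key}
\tau^{-1}v^{0.1}\le1 .
\end{equation}
For a power $\mathsf w$ of $\langle p\rangle$, let $S(\mathsf w)$ be the class of symbols with
\[
|\partial_w^k\partial_p^lb|\le C_{kl}\,\mathsf w\,(rv^{0.3})^{-|k|}(\mu v^{1.3})^{-|l|}.
\]
This is a standard H\"ormander class, in which each order of the calculus gains the factor $(r\mu v^{1.6})^{-1}=v^{0.4}$. Let $\Op$ be the Weyl quantization. From \cite[Sections 18.5--18.6]{Ho} we use the composition formula, the $L^2$ boundedness of $\Op S(1)$, and the sharp G\aa rding inequality: $\Op(b)\ge-C$ if $0\le b\in S(v^{-0.4})$. The constants depend only on symbol seminorms.

\begin{proposition}\label{escape}
There are $c_0>0$ and real, rotation invariant symbols $g_n$, $n\ge n_0$, with the following properties. All symbol bounds are uniform in $n$.
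\begin{enumerate}[label=(\roman*)]
\item $g_n\in S(1)$ and $ng_n\in S(\tau^{-1})$. The supports lie in a fixed set $\Sigma$ on which $|p|\geq1$, $|p_j|\asymp|p|$ and $|w_j-w_k|\asymp\langle p\rangle^{-1/\gamma}$ for all $j\ne k$.
\item $\{E,g_n\}=c_0ng_n+b_n+d_n\cdot J$, where $0\le b_n\in S(\tau^{-1})$ and $d_n\in S(1)$.
\item There are normalized, rotation invariant functions $\psi_k\in\mathcal S(\R^{18})$ which concentrate at $w=0$, whose Fourier supports tend to infinity within the projection of $\Sigma$, and such that $\|\Op(g_n)\psi_k-\psi_k\|\to0$ as $k\to\infty$, for each $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi(t)=\exp(t/(t-1))$ for $t<1$ and $\chi(t)=0$ for $t\ge1$. Then $\chi(0)=1$ and $-\chi'\ge\chi/4$ on $[-1,\infty)$. Let $\chi_1\ge0$ be a cut-off with small support, equal to one near zero. Define
\[
F_n:=v^{-0.6}\Phi+\bigl(\log(r^\gamma\mu)\bigr)^2+n\tau,\qquad g_n:=\chi(F_n)\chi_1(\hat J).
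\]
In a small coordinate patch, $v^{-0.6}\Phi\ge-1$. Where $F_n\le1$ we therefore have
\begin{equation}\label{supp}
|(\zeta,y)|\le Cv^{0.3},\qquad r^\gamma\mu\asymp1,\qquad n\tau\le2 .
\end{equation}
So the variables $\mu,r,v,\tau$ are comparable with the weights of the same name. Since $\gamma<2$, $\mu$ is large and $v$ is small when $n$ is large. Thus $g_n$ extends smoothly by zero.

(i) The vector $e_3(p)$ varies on the scale $\mu$. The vectors $p_j-(e_3\cdot p_j)e_3$ are $O(\mu v)$, their derivatives of order $l\ge1$ are $O(\mu^{1-l})$, and for $j=2$ the length is comparable with $\mu v$. It follows that the frame and the functions $f,y,\hat J,\log r,\log\mu$ have derivatives $\partial_w^k\partial_p^l$ of size $O(r^{-|k|}(\mu v)^{-|l|})$. Together with \eqref{supp}, this gives (i).

(ii) By Lemma \ref{lyap}, \eqref{rates} and \eqref{supp}, on the support of $g_n$ we have
\[
Y(v^{-0.6}\Phi)\le Cv^{-0.6}(v+v^{-1}v^{1.8})\le Cv^{0.2},\qquad Y\log(r^\gamma\mu)=O(v^{0.3}),\qquad Y\tau\le-\tfrac12(2-\gamma)\lambda\tau .
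\]
By \eqref{key}, $\tau^{-1}YF_n\le-4c_0n$ for some $c_0>0$ and all large $n$. The form of $Y\Phi$ in Lemma \ref{lyap} also shows that $YF_n$ satisfies the estimates of $S(1)$ on this support. Hence
\[
b_n:=\chi_1(\hat J)\bigl(\chi'(F_n)\,\tau^{-1}YF_n-c_0n\chi(F_n)\bigr)
\]
is non-negative and belongs to $S(\tau^{-1})$.

The difference $\{E,g_n\}-c_0ng_n-b_n$ vanishes at $\hat J=0$. It belongs to $S(\tau^{-1}v^{-1.3})$, because on the support the relative velocities $\partial_pE$ obey the estimates of $S(v)$, and $\partial_wE$ those of $S(r^{-2})$. Apply Taylor's formula in $\hat J$. This only moves $x_1$, and it costs at most $v^{-0.3}$. Since $\hat J=v^2J_\perp$, the difference is $d_n\cdot J$ with $d_n\in S(\tau^{-1}v^{0.4})\subset S(1)$.

(iii) Take points $(\bar w^k,\bar p^k)$ with $\zeta=y=0$, $r^\gamma\mu=1$ and $\mu\to\infty$. Let $s=\mu v^{3/2}$, fix a non-zero bump function $A$, and put
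\[
\hat\psi_k(p)=C_k\,e^{-i\bar w^k\cdot\bar p}\,A\bigl((\bar p-\bar p^k)/s\bigr).
\]
The gradient of $p\mapsto\bar w^k\cdot\bar p$ is the point $w$ with $\bar w=\bar w^k$ and $J=0$. For $p$ in the support of $\hat\psi_k$, this point has $(\zeta,y)=O(v^{1/2})$, so that $g_n\to1$ there. In the variable $p/s$, the amplitude has bounded derivatives. The derivatives of the phase of order at least two are bounded too, because $s^2r/(\mu v)=1$.

A partition of unity into cubes of side $s$ thus writes $\psi_k$ as a sum of wave packets with uniformly Schwartz profiles, of widths $s$ in $p$ and $s^{-1}=rv^{1/2}$ in $w$. These widths are smaller than the scales of $S(1)$ by the factor $v^{0.2}$. So $\Op(g_n)-1$ maps each packet to one whose profile tends to zero in $\mathcal S$, uniformly. Packets over different cubes are almost orthogonal, and (iii) follows.
\end{proof}

The substitution $p\mapsto t^2p$ carries the flow of $E$ for the charges $q$ to the flow for $tq$, and it preserves the symbol classes. Proposition \ref{escape} therefore holds for all $q$ in an open cone $\mathcal Q$ containing $q^0$.

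\section{Proof of Theorem \ref{main}}\label{s3}

Let $(q_1,\dots,q_7)\in\mathcal Q$. In $L^2(\R^{18};(\C^4)^{\otimes7})$ consider
\[
\Hr:=T+V,\qquad T:=\sum_{j=1}^7T_j,\qquad T_j:=\alpha_j\cdot p_j,
\]
where $p_j=-i\nabla_{w_j}$ for $j\le6$ and $p_7=-\sum_{j\le6}p_j$. The domain is $C_c^\infty$. By Hardy's inequality, $\Hr$ is bounded from $H^1$ to $L^2$. Scalar products are antilinear in the first entry.

\begin{proposition}\label{comm}
There are self-adjoint operators $G_n$, $n\ge n_0$, and a constant $C$ independent of $n$, such that $\|G_n\|\le C$ and
\begin{equation}\label{ineq}
-2\im\langle\Hr^*\psi,G_n\psi\rangle\ge c_0n\langle\psi,G_n\psi\rangle-C\|\psi\|^2\qquad\text{for }\psi\in\D(\Hr^*)\cap\D(|w|^{-1/2}).
\end{equation}
Moreover, the mean of $\langle\psi_k\mathsf e,G_n\psi_k\mathsf e\rangle$ over an orthonormal basis of spinors $\mathsf e$ tends to $2^{-7}$ as $k\to\infty$.
\end{proposition}

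\begin{proof}
We write $O(1)$ for operators bounded uniformly in $n$. We call a symbol \emph{localized} if it is supported in $\Sigma$ modulo symbols of arbitrarily negative order. This property is preserved under composition.

\emph{Step 1: singular multipliers.} Let $\vartheta=\vartheta_0(\langle p\rangle^{1/\gamma}w)$, where $\vartheta_0\in C_c^\infty$ is supported away from all collisions and $\vartheta=1$ near $\Sigma$. If $b$ is localized, then $(1-\vartheta(w,D))\Op(b)$ is bounded from $L^2$ to $H^1$. Here $\vartheta(w,D)$ is the left quantization. For $F=V$ or $F=|w|^{-1/2}$, Hardy's inequality gives
\begin{equation}\label{mult}
F\Op(b)=(F\vartheta)(w,D)\Op(b)+O(1).
\end{equation}
The symbol $F\vartheta$ is smooth and equals $F$ near $\Sigma$. So products of $V$ with localized operators obey the usual composition formula, up to $O(1)$.

\emph{Step 2: the commutator.} Let $\Pi(p)$ be the projection $\prod_{j=1}^7\frac12(1+\varsigma_jT_j/|p_j|)$, multiplied by a rotation invariant cut-off of order zero which equals one near $\Sigma$ and is supported where all $|p_j|\asymp\langle p\rangle$. Then $T\Pi=t\Pi$ for a smooth scalar symbol $t$, equal to $\sum\varsigma_j|p_j|$ on the support of $\Pi$. Put $G'=\Pi\Op(g_n)\Pi$.

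In the Weyl commutator of scalar symbols the terms of even order vanish. For $V$ and $g_n$, the terms of order at least three have weight $r^{-1}(r\mu v^{1.3})^{-3}=\tau^{-1}v^{0.1}$. For $t$ and $g_n$ they have weight $\mu(\mu rv^{0.3})^{-3}=\tau^{-1}v^{1.1}$. The commutator of $V$ with $\Pi$ has weight $\tau^{-1}$, so only its principal symbol matters. By \eqref{key} and the Leibniz rule,
\[
i[\Hr,G']=\Pi\Op(\{E,g_n\})\Pi+\Op(g_n\{V,\Pi\})+O(1).
\]

We remove the second term by the usual adiabatic correction, see \cite{Te}. Near $\Sigma$ we have $\{V,\Pi\}=\sum_{j=1}^7C_j$, where $C_j=-\nabla_{X_j}V\cdot\partial_{p_j}\Pi$ and only the $j$-th factor of $\Pi$ is differentiated. The matrix $C_j$ anticommutes with $T_j$ and commutes with the other $T_k$. Hence $\Xi:=\sum_jiT_jC_j/(2|p_j|^2)$ is Hermitian and satisfies $i[T,\Xi]=-\{V,\Pi\}$ as a matrix.

Let $G''=\Op(g_n\Xi)$. Its symbol is in $S(v^4)$, and therefore
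\[
i[\Hr,G'']=-\Op(g_n\{V,\Pi\})+O(1),\qquad nG''=O(1).
\]
Indeed, the other terms of this commutator have weight at most $v^4(rv^{0.3})^{-1}=\tau^{-1}v^{1.7}$.

Let $\mathsf P$ be the projection onto total angular momentum at most $7/2$. It commutes with $\Hr$, $\Pi$, $G'$, $G''$ and functions of $|w|$, and it preserves $C_c^\infty$ and $H^1$. On its range the orbital angular momentum $\Op(J)$ is bounded. Define $G_n:=\mathsf P(G'+G'')$.

Now insert Proposition \ref{escape}(ii). The sharp G\aa rding inequality gives $\Op(b_n)\ge-C$. Since $J$ is quadratic,
\[
\Op(d_n\cdot J)=\tfrac12\bigl(\Op(d_n)\cdot\Op(J)+\Op(J)\cdot\Op(d_n)\bigr)+O(1),
\]
so $\mathsf P\Pi\Op(d_n\cdot J)\Pi\mathsf P=O(1)$. This proves \eqref{ineq} for $\psi\in C_c^\infty$.

Up to operators of negative order, $G'+G''$ equals $\Pi^2\Op(g_n)$. Moreover $\mathsf P\psi_k\mathsf e=\psi_k\mathsf e$, and $\Pi$ has rank $2^7$ in dimension $4^7$. So the last assertion follows from Proposition \ref{escape}(iii).

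\emph{Step 3: the domain.} On $\Sigma$ we have $w\to0$ as $|p|\to\infty$. Hence $G_n$ maps $L^2(\{|w|\ge s\})$ boundedly into $H^1$, for each $s>0$. If $\psi\in\D(\Hr^*)$ vanishes near $w=0$, then $\langle\Hr^*\psi,G_n\psi\rangle=\langle\psi,\Hr G_n\psi\rangle$, and the right-hand side is continuous on $L^2(\{|w|\ge s\})$. By approximation, \eqref{ineq} holds for such $\psi$.

By \eqref{mult}, $|w|^{-1/2}(G'+G'')=A+O(1)$ with $A\in\Op S(r^{-1/2})$ localized. In the same way $A^*=|w|^{-1/2}(|w|^{1/2}\vartheta)(w,D)A^*+O(1)$, where $(|w|^{1/2}\vartheta)(w,D)A^*$ is bounded. Taking adjoints, we get
\begin{equation}\label{weight}
\||w|^{-1/2}G_n\psi\|\le C\bigl(\||w|^{-1/2}\psi\|+\|\psi\|\bigr).
\end{equation}

For general $\psi$, apply \eqref{ineq} to $\psi_s=\chi_2(|w|/s)\psi$, where $\chi_2$ is smooth, vanishes on $[0,1]$ and equals one on $[2,\infty)$. The derivative of the cut-off contributes at most
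\[
C\,\||w|^{-1/2}\psi\|_{L^2(|w|\le2s)}\,\||w|^{-1/2}G_n\psi_s\| .
\]
By \eqref{weight} this tends to zero with $s$, and the other terms converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Use the variables $w$ and $X'=(X_7,\dots,X_N)$. Let $\varphi(X')$ be a normalized test function with values in the spinor space of the particles $8,\dots,N$. Let $0\le\chi_3(w)\le1$ be a test function equal to one near zero. Choose their supports so that all the potentials in \eqref{H}, except $V$, are bounded on the support of $\chi_3\varphi$. Define $\Theta\psi:=\chi_3\psi\otimes\varphi$.

Then $H\Theta-\Theta\Hr$ is bounded. So $\Theta^*$ maps $\D(H_{max})$ into $\D(\Hr^*)$, and $\Hr^*\Theta^*-\Theta^*H_{max}$ is bounded. By Proposition \ref{comm}, the operator $\mathbf G_n:=\Theta G_n\Theta^*$ satisfies
\begin{equation}\label{full}
-2\im\langle H_{max}\Psi,\mathbf G_n\Psi\rangle\ge c_0n\langle\Psi,\mathbf G_n\Psi\rangle-C'\|\Psi\|^2
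\end{equation}
on $\D(H_{max})\cap\D(|w|^{-1/2})$, with $C'$ independent of $n$. Testing on $\Theta\psi_k\mathsf e$ shows that the supremum of the spectrum of $\mathbf G_n$ is at least $2^{-7}$.

Suppose that a self-adjoint extension $\widetilde H$ has a core in $\D(|w|^{-1/2})$. Then \eqref{full} extends to $\D(\widetilde H)$. Fix $n$ with $2^{-8}c_0n>C'$, and a unit vector $\Psi\in\D(\widetilde H)$ with $\langle\Psi,\mathbf G_n\Psi\rangle>2^{-8}$. The function
\[
u(t):=\langle e^{-it\widetilde H}\Psi,\mathbf G_ne^{-it\widetilde H}\Psi\rangle
\]
satisfies $u'\ge c_0nu-C'$, so it grows exponentially. This contradicts the boundedness of $\mathbf G_n$. The particular cases in (ii) follow from $|X_j-X_k|\le2|w|$ and Kato's inequality $|X|^{-1}\le\frac\pi2\sqrt{-\Delta}$ in $\R^3$.

Since $C_c^\infty\subset\D(|w|^{-1/2})$, the operator $H_{min}$ is not essentially self-adjoint. It commutes with the antiunitary map $\Psi\mapsto\prod_j(\alpha_j^1\alpha_j^3)\overline\Psi$, so its deficiency indices are equal. This gives (i).
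\end{proof}

\begin{remark}\label{pauli}
After shrinking $\mathcal Q$, the charges $q_1,\dots,q_7$ are distinct. If the supports of $\chi_3$ and $\varphi$ are small, the images of $\Theta\psi_k\mathsf e$ under permutations of identical particles then have disjoint supports. Antisymmetrization thus reduces the expectation of $\mathbf G_n$ by at most the factor $N!$, and the same proof applies in the fermionic space.
\end{remark}

\section{Proof of Theorem \ref{classical}}\label{s4}

In this section we drop the superscript from $z^0$ and $M^0$. Products of vectors in $\R^7$ are taken componentwise, and $u_{jk}:=u_j-u_k$. Set $\kappa_{jk}=q_jq_k|X_j-X_k|^{-3}$. Define symmetric matrices $M,L,S$ by their bilinear forms
\[
M[u,u']=\sum_jM_ju_ju'_j,\quad L[u,u']=\sum_{j<k}\kappa_{jk}u_{jk}u'_{jk},\quad S[u,u']=\sum_{j<k}\frac{\kappa_{jk}u_{jk}u'_{jk}}{1+(a_j+a_k)^2/4},
\]
and put $K=L+M$. Then \eqref{config} reads
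\begin{equation}\label{LM}
Ka=0,\qquad Lz=\gamma M\one,\qquad M[a,a]=0 .
\end{equation}

\subsection{The configuration}
We use a triple $\mathcal C_0=\{1,2,3\}$ and two distant pairs $\mathcal C_1=\{4,5\}$ and $\mathcal C_2=\{6,7\}$. Let $\one_b$ be the indicator of $\mathcal C_b$. We prescribe
\begin{equation}\label{Ib}
\sum_{j\in\mathcal C_b}M_ja_j^2=I_b,\qquad(I_0,I_1,I_2)=(-1,2,-1),
\end{equation}
which implies the last equation of \eqref{LM}.

\emph{The isolated triple.} Let $a_1>a_2>a_3$ satisfy $\sum a_j=0$, $\sum a_j^2=40$ and $a_2=\eta$, with $\eta$ small. For the triple alone, the force equations and \eqref{Ib} are solved by
\begin{equation}\label{triple}
M_j=\frac{I_0}{a_{jk}a_{jl}},\qquad\kappa_{jk}=I_0\,\frac{2\gamma-a_ja_k}{a_{jk}^2a_{jl}a_{kl}},\qquad\{j,k,l\}=\{1,2,3\}.
\end{equation}
For $\eta=0$ and $\gamma=2$ this gives
\begin{equation}\label{sym}
a=\sqrt{20}\,(1,0,-1),\quad M=\tfrac{I_0}{40}(1,-2,1),\quad\kappa_{12}=\kappa_{23}=\tfrac{I_0}{200},\quad\kappa_{13}=-\tfrac{3I_0}{200}.
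\end{equation}
The product of the three weights is positive, so they come from real charges. For $\gamma=2$, the identities $a_ja_k=a_l^2-20$ and $a_{jk}^2=80-3a_l^2$ show that $(q_1,q_2,q_3)$ is proportional to $(\rho(a_1^2),-\rho(a_2^2),\rho(a_3^2))$, where
\[
\rho(t)=(80-3t)^{-1}(24-t)^{-1}(4+t)^{-3/2}.
\]
We have $\rho(20)>\rho(0)$ and $\rho'(20)>0$. Thus the total charge $Q=q_1+q_2+q_3$ is non-zero. The dipole moment $D=\sum_{j\le3}q_ja_j$ is proportional to $\eta\,(\rho(0)+\rho(20)+40\rho'(20))+O(\eta^2)$, so $D\ne0$ for small $\eta\ne0$.

\emph{The pairs.} Let $R_1=\pm\eps^{-5}$ and $R_2=\pm\eps^{-7}$, with signs to be chosen later. We look for a solution with
\begin{gather*}
a_{2b+2}=R_b+\frac{\Delta_b}{2R_b},\qquad a_{2b+3}=-R_b+\frac{\Delta_b}{2R_b},\qquad M_j=\frac{\tilde M_j}{R_b^2}\quad(j\in\mathcal C_b,\ b=1,2),\\
(q_4,q_5,q_6,q_7)=(\eps^{-10}\tilde q_4,\ \eps^5\tilde q_5,\ \eps^{-4}\tilde q_6,\ \eps^{-3}\tilde q_7).
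\end{gather*}

\begin{lemma}\label{exist}
For small $\eps$ and $\eta$, and for $\gamma$ near $2$, equations \eqref{LM} and \eqref{Ib} have a solution that depends continuously on the parameters. As $\eps\to0$, the triple tends to \eqref{triple}, and
\begin{equation}\label{asy}
\begin{gathered}
\Delta_b\to2\gamma,\qquad R_b^2M_j\to I_b/2\quad(j\in\mathcal C_b),\qquad R_b^2\kappa_{2b+2,2b+3}\to-I_b/4,\\
R_1^4\kappa_{j4}\to2\gamma I_1q_j/Q\quad(j\le3),\qquad R_2^4\kappa_{46}\to2\gamma I_2 .
\end{gathered}
\end{equation}
All other weights between different clusters are $O(\eps^{29})$.
\end{lemma}

\begin{proof}
The distance from $\mathcal C_b$ to the preceding clusters is asymptotic to $R_b^2/2$, which gives the orders of all the weights. For the particles of $\mathcal C_b$, $b=1,2$, multiply the horizontal equations by $R_b$ and the vertical ones by $R_b^2$. The system is then smooth at $\eps=0$, where the triple decouples.

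For the triple we take as unknowns its three masses, its three charges and a common shift of $a_1,a_2,a_3$. Its seven equations are non-degenerate. Indeed, the two components of the total force and \eqref{Ib} determine the masses. The total torque then gives $\sum M_ja_j^3=I_0\sum a_j=0$, which determines the shift. The three remaining equations determine the weights linearly, because the points are not collinear. The weights determine the charges locally.

For a pair, let $k_b$ be the limit of $R_b^2\kappa_{2b+2,2b+3}$, and put $l_1=8Q\tilde q_4$ and $l_2=8\tilde q_4\tilde q_6$. The limit equations are
\[
2k_b=-\tilde M_{2b+2}=-\tilde M_{2b+3},\qquad k_b\Delta_b+\tfrac12l_b=\gamma\tilde M_{2b+2},\qquad-k_b\Delta_b=\gamma\tilde M_{2b+3},
\]
together with $\tilde M_{2b+2}+\tilde M_{2b+3}=I_b$. They have the non-degenerate solution \eqref{asy}. Since $Q\ne0$ and $k_b=\tilde q_{2b+2}\tilde q_{2b+3}/8$, the numbers $k_b,l_b$ determine the $\tilde q_j$. The implicit function theorem concludes the proof.
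\end{proof}

Conditions (F) and (S) are open. For (F), simple imaginary eigenvalues of a Hamiltonian matrix stay imaginary, and the set of resonances of order at most five can only shrink. It is therefore enough to prove stability for $\gamma=2$, and then to decrease $\gamma$ slightly. \emph{From now on $\gamma=2$.}

We fix a small $\eta\ne0$ and let $\eps\to0$. The asymmetry of the triple is needed only to have $D\ne0$. All other limits are continuous in $\eta$, and we display their values at $\eta=0$. The conclusions drawn from these values persist for small $\eta$.

Consider the basis of $\R^7$ formed by $(a\one_0,\one_0,z\one_0)$ and $(a\one_b,R_b\one_b)$, $b=1,2$. By \eqref{sym} and \eqref{asy}, the forms $M,L,S$ have block diagonal limits in this basis:
\begin{equation}\label{blocks}
\begin{array}{llll}
\mathcal C_0:&M\to I_0\begin{pmatrix}1&0&0\\0&0&\frac12\\0&\frac12&5\end{pmatrix},&L\to I_0\diag(-1,0,1),&S\to I_0\diag(-\frac76,0,\frac16),\\[18pt]
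\mathcal C_b:&M\to I_b\diag(1,1),&L\to I_b\diag(-1,0),&S\to I_b\diag(-1,0).
\end{array}
\end{equation}

\subsection{The transverse frequencies}
Identify $\R^2$ with $\C$ and write $x=(a+\mathsf x+i\mathsf y)e^{it}$. The linearized transverse system is
\[
M(\ddot{\mathsf x}-2\dot{\mathsf y})=(K-3S)\mathsf x,\qquad M(\ddot{\mathsf y}+2\dot{\mathsf x})=K\mathsf y .
\]
The function $(\mathsf x\cos\omega t,\mathsf y\sin\omega t)$ solves it exactly when the constant vector $(\mathsf x,\mathsf y)$ is in the kernel of
\[
\mathcal P(\omega)=\begin{pmatrix}\omega^2M+K-3S&2\omega M\\2\omega M&\omega^2M+K\end{pmatrix}.
\]
The energy of such a mode is $\frac\omega4\mathcal P'(\omega)[(\mathsf x,\mathsf y),(\mathsf x,\mathsf y)]$. So at a simple positive root, the sign of the corresponding $\omega_i$ in (F) is the direction in which an eigenvalue of $\mathcal P$ crosses zero.

The forms $M,L,S$ descend to the five-dimensional space $\mathcal U=\{u:M[\one,u]=0\}/\R\one$. Expanding along the rows and columns of $\one$ shows that $\det\mathcal P$ is a non-zero multiple of $(\omega^2-1)^4\det\mathcal P|_{\mathcal U}$. On the other hand, the five symmetry directions and the five constraints contribute the factor $\omega^2(\omega^2-1)^4$ to $\det\mathcal P$. Hence the frequencies of the reduced system are the eighteen roots of the even polynomial $\omega^{-2}\det\mathcal P|_{\mathcal U}$.

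\begin{lemma}\label{freq}
For a suitable choice of the signs of $R_1,R_2$, and for small $\eps$, this polynomial has nine distinct positive roots. One of them has a limit close to $1/\sqrt2$. The others are
\[
t_1\eps^{15/2},\qquad t_2\eps^8,\qquad1\pm t_3^\pm\eps^5,\qquad1\pm t_4^\pm\eps^7,\qquad1+t_5\eps^{10},\qquad1+o(\eps^{10}),
\]
where all the coefficients $t$ have positive limits. The two modes $1\pm t_3^\pm\eps^5$ have energies of opposite signs, and so do the two modes $1\pm t_4^\pm\eps^7$.
\end{lemma}

\begin{proof}
By \eqref{blocks}, $\det\mathcal P$ tends to a non-zero multiple of $\omega^6(\omega^2-1)^{10}(\omega^2-\frac12)$. This gives the first root.

\emph{Roots near zero.} We take the Schur complement of $\mathcal P$ on the vectors $\mathsf x=0$, $\mathsf y=\sum_{b=0}^2\phi_b\,a\one_b$. By \eqref{blocks}, the complementary block is invertible in the limit. Since $Ka=0$,
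\[
K[\mathsf y,\mathsf y]=\sum_{b<b'}\mathsf g_{bb'}(\phi_b-\phi_{b'})^2,\qquad\mathsf g_{bb'}=\sum_{j\in\mathcal C_b,\,k\in\mathcal C_{b'}}\kappa_{jk}a_ja_k .
\]
For the same reason, $K[a\one_b,u]$ involves only weights between different clusters, and it is $O(\eps^{15})$ for every basis vector $u$. By \eqref{asy},
\[
\mathsf g_{01}\sim\frac{8D}{QR_1^3},\qquad\mathsf g_{12}\sim-\frac{4R_1}{R_2^3},\qquad\mathsf g_{02}=O(\eps^{22}).
\]
The first two have exact orders $\eps^{15}$ and $\eps^{16}$. The Schur complement is
\[
\mathsf g_{01}(\phi_0-\phi_1)^2+\mathsf g_{12}(\phi_1-\phi_2)^2+\omega^2\sum_bn_b\phi_b^2+o(\omega^2)+O(\eps^{22}).
\]
Here $n_b$ is the limit of $M-4M(K-3S)^{-1}M$ on $a\one_b$, so that $(n_0,n_1,n_2)=(\frac17,-\frac23,\frac13)$. Rescale $\omega^2$ first by $\eps^{15}$ and then by $\eps^{16}$. The determinant changes sign at
\[
\omega^2\sim-\mathsf g_{01}\Bigl(\frac1{n_0}+\frac1{n_1}\Bigr)=-\tfrac{11}2\mathsf g_{01},\qquad\omega^2\sim-\mathsf g_{12}\Bigl(\frac1{n_0+n_1}+\frac1{n_2}\Bigr)=-\tfrac{12}{11}\mathsf g_{12}.
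\]
We choose the sign of $R_1$, and then that of $R_2$, to make both values positive.

\emph{Roots near one.} Put $\omega=1-\nu$, $\mathsf x=u+\tilde u$ and $\mathsf y=\tilde u-u$. The form $\frac12\mathcal P$ becomes
\begin{equation}\label{near1}
(L+\nu^2M)[u,u]+(L+(2-\nu)^2M)[\tilde u,\tilde u]-\tfrac32S[u+\tilde u,u+\tilde u].
\end{equation}
Let $P_b=M[\one_b,\one]\sim I_bR_b^{-2}$ for $b=1,2$. Summing $Ka=0$ over a cluster gives $\bar a_b:=M[\one_b,a]/P_b=O(|R_b|^{-1})$ and $M[\one_0,a]=O(\eps^{15})$. With $e=2z\one_0/I_0$, we use the following basis of $\mathcal U$:
\[
u_0=a\one_0-M[\one_0,a]\,e,\qquad u_b=(a-\bar a_b)\one_b,\qquad v_b=P_b^{-1}\one_b-e\qquad(b=1,2).
\]
From \eqref{asy} and \eqref{blocks} we read off the following entries, for $b,b'\in\{1,2\}$.
\begin{itemize}
\item $M[v_b,v_{b'}]=\delta_{bb'}/P_b+O(1)$, $\ L[v_b,v_{b'}]\to-4+4\delta_{bb'}/I_b$, and $S[v_b,v_{b'}]\to-\frac23$. The $L$ and $S$ entries between $u_0$ and $v_b$ tend to zero, and the $M$ entries are bounded.
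\item $u_1$ and $u_2$ are $M$-orthogonal to all the other basis vectors. We have $L[u_1,v_1]\sim4/R_1$. All other $L$ and $S$ entries between $\{u_1,u_2\}$ and $\{u_0,v_1,v_2\}$ are $o(\eps^5)$. Those between $u_1$ and $u_2$ are $O(\eps^{16})$.
\item $M[u_b,u_b]\to I_b$, and both $L[u_b,u_b]$ and $S[u_b,u_b]$ equal $-M[u_b,u_b]+o(\eps^{10})$.
\end{itemize}
In the last item, the assertion for $L$ follows from $K[a,u_b]=0$, with error $O(\eps^{15})$. For $S$, note that the two leading terms of $(L-S)[u_b,u_b]$ cancel. The internal edge gives $-4I_bR_b^{-2}$, and the edges to the preceding clusters give $4I_bR_b^{-2}$.

In \eqref{near1} we now eliminate all components of $\tilde u$, and the $u_0$ component of $u$. This is possible for three reasons. The diagonal entries of $\tilde u$ along $v_1,v_2$ tend to infinity. The $2\times2$ block along $u_0$ has an invertible limit. The block along $u_b$ is
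\[
M[u_b,u_b]\begin{pmatrix}\frac12+\nu^2&\frac32\\[2pt]\frac32&\frac92-4\nu+\nu^2\end{pmatrix}+o(\eps^{10}),
\]
whose last entry stays away from zero. What remains, in the components of $u$ along $(v_1,v_2,u_1,u_2)$, is
\[
\begin{pmatrix}\Gamma+\nu^2\diag(R_1^2/2,-R_2^2)&R_1^{-1}\diag(4,0)+o(\eps^5)\\[3pt]R_1^{-1}\diag(4,0)+o(\eps^5)&-\frac49\nu\diag(2,-1)+o(\eps^{10})\end{pmatrix},\qquad\Gamma\to\begin{pmatrix}-1&-3\\-3&-7\end{pmatrix},
\]
where the terms containing $\nu$ have relative error $o(1)$. We consider three scales, each time after a diagonal rescaling of this matrix.
\begin{itemize}
\item For $\nu=s\eps^5$ the limit is $\diag(\frac12s^2-1,\,-s^2,\,-\frac89s,\,\frac49s)$.
\item For $\nu=s\eps^7$ the limit is $(\Gamma-\diag(0,s^2))\oplus\diag(-\frac89s,\frac49s)$. The first block has determinant $s^2-2$.
\item For $\nu=s\eps^{10}$ we eliminate $\Gamma$. Since $(\Gamma^{-1})_{11}\to\frac72$, the limit is $\diag(-\frac89s-56,\,\frac49s)$.
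\end{itemize}
The first two scales give simple roots at $s=\pm\sqrt2$. The block that degenerates is even in $s$, so the two crossings have opposite directions. The third scale gives simple roots at $s=-63$ and $s=0$.
\end{proof}

\begin{lemma}\label{F}
Condition {\rm(F)} holds along a sequence $\eps\to0$.
\end{lemma}

\begin{proof}
Lemma \ref{freq} gives the required form of the quadratic part. Choose a sequence along which the signs of the $\omega_i$ and the set
\[
\mathcal R=\{k\in\Z^9:k\cdot\omega=0,\ 0<|k|_1\le5\}
\]
are constant. None of the first five multiples of $1/\sqrt2$ is close to an integer. So, letting $\eps\to0$, we see that no $k\in\mathcal R$ involves the frequency near $1/\sqrt2$. We also see that the leading terms of the six frequencies near $\pm1$ cancel in $k\cdot\omega$.

If $|k|_1\le3$, these six frequencies therefore contribute either nothing or a single difference, of exact order $\eps^5$, $\eps^7$ or $\eps^{10}$. The two small frequencies have exact orders $\eps^{15/2}$ and $\eps^8$. All these orders are distinct, so no such $k$ belongs to $\mathcal R$.

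Now let $k$ be a vector with non-negative entries in the real span of $\mathcal R$. Then $k\cdot\omega=0$ along the sequence. The two modes $1\pm t_3^\pm\eps^5$ have opposite signs, so their terms of order $\eps^5$ enter $k\cdot\omega$ with the same sign. Both their coefficients must vanish. The same happens at order $\eps^7$. The orders $\eps^{15/2}$, $\eps^8$ and $\eps^{10}$ then remove three more coefficients, and hence also the last one. Thus $k=0$.

By Stiemke's alternative, a subspace of $\R^9$ that meets $[0,\infty)^9$ only at the origin is orthogonal to some $c\in(0,\infty)^9$.
\end{proof}

\subsection{The longitudinal exponents}

\begin{lemma}\label{S}
Condition {\rm(S)} holds for small $\eps$.
\end{lemma}

\begin{proof}
By \eqref{slow}, $\mathcal J+\frac12$ is a real Hamiltonian matrix. So the spectrum of $\mathcal J$ is invariant under $\sigma\mapsto-1-\bar\sigma$. It contains $0$ twice, and hence $-1$ twice. We shall find four eigenvalues with distinct positive imaginary parts. With their conjugates they complete the spectrum, and the symmetry forces their real parts to be $-\frac12$. This proves (S).

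For $x\in\R^7$, viewed as seven points on a line, let $W=V(x,z)-\frac\Lambda2\sum M_jx_j^2$. A critical point of $W$ in $(x,\Lambda)$ near $(a,1)$ is a rigid rotation with angular velocity $\sqrt\Lambda$, on which the five constraints vanish. If the critical point $(a,1)$ is non-degenerate, then $\he$ is the critical value, and
\[
\partial_M\he=-\Lambda x^2/2,\qquad\partial_z\he=\partial_zV .
\]
Write $\delta\Lambda=2\theta$ and $\delta x=u-\theta a$, and set $\pp=(1-\sigma)^{-1}$ and $\pp'=(\sigma+2)^{-1}$. The eigenvalue equations for $\mathcal J$ become $\delta z=\pp\,au$ and $\delta M=-\pp'\,\delta(\partial_zV)$. After substituting them, the linearized critical point equations say that $(u,\theta)$ is in the kernel of the bilinear form
\[
\mathcal B=-V''\bigl[(u-\theta a,\pp\,au),(u'-\theta'a,\pp'au')\bigr]+M[u,u']+\theta M[a,u']+\theta'M[a,u].
\]
Here $-V''[d,d']=\sum_{j<k}\kappa_{jk}\bigl(d_{jk}\cdot d'_{jk}-3(\mathsf n_{jk}\cdot d_{jk})(\mathsf n_{jk}\cdot d'_{jk})\bigr)$, where $\mathsf n_{jk}$ is the unit vector along $X_j-X_k$. At $\pp=\pp'=0$, the form $-\mathcal B$ is the Hessian of $W$. Once this is known to be non-degenerate, every non-real zero $\sigma$ of $\det\mathcal B$ is an eigenvalue of $\mathcal J$.

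The estimates that follow are uniform for $|\im\sigma|\ge\frac12$, including $\sigma=\infty$. First consider the vectors $u=\one_b$, $\theta=0$, for $b=1,2$, and put $s_b=|\pp|+|R_b|^{-1}$. The mass term and the internal edge give the diagonal entry
\begin{equation}\label{tilt}
I_b(R_b^{-2}-\pp\pp')+o(s_b^2).
\end{equation}
The entry between these two vectors is $o(s_1s_2)$. Their entries with $\theta$, with $a\one_1,a\one_2$, and with vectors supported on the triple are $O(s_b/|R_b|)$. To see this, note that $\one_b$ produces displacements $O(|R_b|s_b)$. On the internal edge the relative displacement is vertical, while $\mathsf n_{jk}$ is horizontal up to $O(|R_b|^{-1})$. On an edge from $\mathcal C_{b'}$, $b'\ge b$, to a preceding cluster, the weight is $O(R_{b'}^{-4})$ and the other displacement is $O(R_{b'}^2)$. Finally $M[\one_b,a]=O(|R_b|^{-3})$. So the vectors $\one_b/s_b$ decouple in the limit.

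The remaining six variables are $\theta$ and the coefficients in
\[
u=\sum_{b=0}^2\phi_b\,a\one_b+(A,A-C,A,0,0,0,0).
\]
By \eqref{sym} and \eqref{asy}, in these variables $\mathcal B$ tends to $\mathcal B_1\oplus\mathcal B_2$, where
\begin{align*}
\mathcal B_1&=\sum_{b=0}^2I_b\bigl((3-8\pp\pp')\phi_b\phi_b'-\theta\phi_b'-\theta'\phi_b\bigr)+\tfrac{I_0}2\bigl((1-2\pp)\phi_0-\theta\bigr)\bigl((1-2\pp')\phi_0'-\theta'\bigr),\\
\mathcal B_2&=\tfrac{I_0}{200}\bigl(-300\pp\pp'AA'+10(1-\pp)AC'+10(1-\pp')CA'-9CC'\bigr).
\end{align*}
In $\mathcal B_1$, each cluster contributes $I_b\bigl(2(\phi_b-\theta)(\phi_b'-\theta')-8\pp\pp'\phi_b\phi_b'\bigr)$ to $-V''$, the triple also contributes the last product, and we have used $\sum I_b=0$.

Since $\pp+\pp'=3\pp\pp'$, the determinant of $\mathcal B_2$ is a non-zero multiple of $29\pp\pp'-1$. At $\pp=\pp'=0$, the sum in $\mathcal B_1$ has a one-dimensional kernel, spanned by $\phi_b=1$, $\theta=3$, and the last product does not vanish on it. So $\mathcal B_1$ is non-degenerate there. With \eqref{tilt}, this shows that the Hessian of $W$ is non-degenerate. When $\pp\pp'=\frac38$, the form $\mathcal B_1$ has the null vector $\phi_0=\theta=0$, $(\phi_1,\phi_2)=(1,2)$.

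By Rouch\'e's theorem, $\det\mathcal B$ has zeros in the upper half-plane at which $(\pp\pp')^{-1}=2-\sigma-\sigma^2$ is asymptotic to
\[
\tfrac83,\qquad29,\qquad R_1^2,\qquad R_2^2 .
\]
For the last two we use \eqref{tilt}, in the variable $\sigma/|R_b|$. These four numbers are distinct and exceed $\frac94$, so the four zeros have distinct positive imaginary parts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
Fix $\eta$, the signs of $R_1,R_2$, and a small $\eps$ in the sequence of Lemma \ref{F}. By Lemmas \ref{F} and \ref{S}, the configuration of Lemma \ref{exist} is stable for $\gamma=2$. It remains stable for $\gamma<2$ close enough to $2$.
\end{proof}

\end{document}
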